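\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\P{\mathcal P}
\def\A{\mathcal A}
\def\O{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\spn}{span}

\title{The sharp $L^p$ threshold for Fourier support on manifolds of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For all $n>2d$ we determine the largest exponent $p_*(d,n)$ such that no $d$-dimensional $C^n$ submanifold of $\R^n$ carries the Fourier transform of a nonzero function in $L^{p_*}$. It is piecewise linear in $n$ and grows like $n^{1+1/d}$. It equals the recent bound of Deodhar when $n\le\binom{d+3}{3}-1-\frac{d(d-1)}3$, and it is strictly larger for every other $n$. Optimality comes from moment estimates for oscillatory integrals with polynomial phase. The same estimates show that the convergence exponent of Tarry's problem in $d$ variables and degree $k$ is $\binom{d+k}{d+1}+d$. For $k\ge3$ this was known only when $d\le2$.
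\end{abstract}
\maketitle

\section{Introduction}

Let $M\subset\R^n$ be a submanifold of dimension $d$, and let $u\in L^p(\R^n)$ satisfy $\supp\widehat u\subseteq M$. Agranovsky and Narayanan \cite{AN} showed that $u$ vanishes if $p\le2n/d$, and that this is optimal when $n\le2d$. Deodhar \cite[Theorem~1.1]{Deo} recently improved the exponent in the remaining range. With his parameter written as $h+1$, his theorem says that if $M$ is $C^n$, $1\le h\le d$ and $n>(h+1)d-\binom h2$, then
\begin{equation}\label{eq:deo}
u\equiv0\qquad\text{whenever}\qquad 2\le p\le\frac{6n-h(h+3)}{3d-h}.
\end{equation}

What is the best exponent that depends only on $d$ and $n$? We answer this in all dimensions. Put
\[
N_k=\binom{d+k}{k}-1,\qquad T_k=T_k(d)=\binom{d+k}{d+1},
\]
and
\begin{equation}\label{eq:pstar}
p_*(d,n)=\max_{k\ge2,\ 1\le h\le d}\left\{T_k+1+\frac{k(k+1)(n-N_k)+h(d-h)}{(k+1)d-h}\right\}.
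\end{equation}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $n>2d$.
\begin{enumerate}
\item[(i)] If $u\in L^p(\R^n)$ with $2\le p\le p_*(d,n)$, and $\widehat u$ is supported in a $C^n$ manifold of dimension $d$, then $u\equiv0$.
\item[(ii)] There are a real-analytic manifold $M\subset\R^n$ of dimension $d$ and a nonzero $u$ with $\supp\widehat u\subseteq M$ that belongs to $L^p(\R^n)$ for every $p>p_*(d,n)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The terms of \eqref{eq:pstar} with $k=2$ are the exponents in \eqref{eq:deo}. One of them is the maximum exactly when $n\le N_3-d(d-1)/3$. So part (ii) shows that Deodhar's theorem is sharp in that range, and part (i) improves it for every larger $n$. For surfaces:
\[
\begin{array}{c|ccccccc}
n&5&6&7&8&9&10&14\\ \hline
\text{bound \eqref{eq:deo}}&26/5&13/2&8&19/2&11&25/2&37/2\\
p_*(2,n)&26/5&13/2&8&19/2&78/7&13&190/9
\end{array}
\]
\end{remark}

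Testing an extension estimate on the constant function gives the following.

\begin{corollary}
Let $n>2d$, and let $\sigma\ne0$ be a finite positive measure with compact support in a $d$-dimensional $C^n$ submanifold of $\R^n$. An estimate $\|\widehat{g\,d\sigma}\|_{L^q}\lesssim\|g\|_{L^r(d\sigma)}$ can hold only if $q>p_*(d,n)$.
\end{corollary}

\subsection{History and Motivation}
For curves, $p_*(1,n)=(n^2+n+2)/2$. This is the threshold for the moment curve found by Guo, Iosevich, Zhang and Zorin-Kranich \cite{GIZZ}.

For general $d$, Cao, Li, Miao and Pang \cite[Proposition~7.13]{CLMP} proved uniqueness for $p<1+D/d$, where $D$ is the least sum of the degrees of $n$ distinct nonconstant monomials. Cao and Pham \cite{CP} refined this in terms of the osculating spaces, and reached the endpoint when these have constant dimensions. The exponent $1+D/d$ comes from covering $M$ by balls, and it is the largest term of \eqref{eq:pstar} with $h=d$. For $d\ge2$ and $k\ge3$, the exponent $p_*$ exceeds both $1+D/d$ and \eqref{eq:deo} on an interval of dimensions $n$ around $N_k$.

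The additional gain comes from averaging over the directions of anisotropic boxes. For Parsell--Vinogradov manifolds this idea is due to Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} and to Bi and Sun \cite{BS}. We combine it with Deodhar's test functions. The new difficulty in part (i) is that, on an arbitrary manifold, different directions need not be almost orthogonal. Most of the paper is devoted to part (ii).

\subsection{Moments of oscillatory integrals and Tarry's problem}
The $(k,h)$ term of \eqref{eq:pstar} solves $c_{k,h}(p)=n$, where
\[
c_{k,h}(p)=N_k+\frac{(p-T_k-1)\big((k+1)d-h\big)-h(d-h)}{k(k+1)}.
\]
It corresponds to boxes with $h$ sides $R^{-1/(k+1)}$ and $d-h$ sides $R^{-1/k}$. Order the pairs $(k,h)$ lexicographically, and define the nodes
\[
p_{k,h}=T_k-d+2h,\qquad n_{k,h}=N_k+\frac{h(h-1)}{k+1}-\frac{(d-h)(d-h+1)}k .
\]
Substitution shows that the line $c_{k,h}$ passes through $(p_{k,h},n_{k,h})$ and through the next node. The nodes increase from $(4,2d)$ and the slopes decrease. Hence $c=\min c_{k,h}$ is, for $p\ge4$, the polygon through the nodes, and $c(p_*(d,n))=n$.

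Let $\P_K$ be the space of real polynomials of degree at most $K$ on $\R^d$. For a cube $\Omega$ put $I(P)=\int_\Omega e^{2\pi iP(x)}\,dx$.

\begin{theorem}\label{thm:moment}
Let $k\ge2$, $1\le h\le d$ and $K=k+1$. If $h=1$ and $k\ge3$, we also allow $K=k$. Then for all $\varepsilon>0$ and $R\ge2$,
\[
R^{-N_K}\int_{\{P\in\P_K:\ P(0)=0,\ \|P\|\le R\}}|I(P)|^{p_{k,h}}\,dP\lesssim_\varepsilon R^{-n_{k,h}+\varepsilon}.
\]
\end{theorem}

The heuristic that such moments are decided by a competition between singularities goes back to Berry \cite{Be}.

Tarry's problem asks for the infimum of the $p$ for which $|I(P)|^p$ is integrable over all $P\in\P_k$ with $P(0)=0$, where $\Omega=[0,1]^d$. The answer is $T_k+d$ when $d=1$ \cite{ACK}, when $k=2$ \cite{Mo}, and when $d=2$ \cite{BGZZ}. Bi and Sun \cite{BS} proved that it is always at least $T_k+d$, and they expected equality. We confirm this.

\begin{theorem}\label{thm:tarry}
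For $d\ge1$ and $k\ge3$, the function $|I(P)|^p$ is integrable over $\{P\in\P_k:P(0)=0\}$ for every $p>T_k+d$. Hence the convergence exponent of Tarry's problem is $\binom{d+k}{d+1}+d$.
\end{theorem}

\subsection{Outline of the rest of the paper}
Section~\ref{sec:not} fixes notation. Section~\ref{sec:tr} contains the main estimate. It says that amplitudes supported near many points in general position need a smaller exponent than the Tarry exponent. Section~\ref{sec:thm} proves the theorems, and Section~\ref{sec:lem} proves the lemmas. The proof of Theorem~\ref{thm:main}(i) can be read independently of the rest.

\section{Notations and definitions}\label{sec:not}

\textbf{Conventions.} We write $e(t)=e^{2\pi it}$, and $\|P\|$ for the largest absolute value of a coefficient of $P$. The notation $X\lessapprox Y$ means $X\le C_\varepsilon R^\varepsilon Y$ for every $\varepsilon>0$. We use the identities
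\[
\sum_{|\alpha|\le k}\alpha_i=T_k,\qquad T_k(d)=T_{k-1}(d)+T_k(d-1).
\]
A \emph{box} is an affine map $\psi(x)=z+O\operatorname{diag}(\delta_1,\dots,\delta_d)x$ with $|z|\lesssim1$, $O$ orthogonal, and dyadic $1\gtrsim\delta_1\ge\dots\ge\delta_d$. Put $|\psi|=\delta_1\cdots\delta_d$. The map $P\mapsto P\circ\psi$ on $\P_k$ has Jacobian $|\psi|^{T_k}$.

\smallskip
\textbf{Amplitudes.} An \emph{amplitude} is a measurable function $g(\tau,x)$ on $\R\times\R^d$, bounded by $1/\kappa$ and supported where $\kappa\le|\tau|\le1/\kappa$ and $|x|\le1/\kappa$. Constants may depend on $\kappa>0$, but not on $g$. Set
\[
Eg(P)=\iint e(\tau P(x))g(\tau,x)\,d\tau\,dx,\qquad E^*g(P)=\sup_{\|\chi\|_{C^{d+2}}\le1}|E(g\chi)(P)|,
\]
where $\chi=\chi(\tau,x)$. We use three elementary facts.
\begin{enumerate}
\item[(E1)] A fixed polynomial $P_0$ of any degree can be absorbed: $E^*g(P_0+P)=E^*(g\,e(\tau P_0))(P)$. Also $E^*g(P+P')\approx E^*g(P)$ if $P'$ has bounded degree and $\|P'\|\lesssim1$.
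\item[(E2)] Expanding $\chi$ in a Fourier series gives $E^*g\lesssim\sum_\nu w_\nu|Eg_\nu|$, with $\sum w_\nu\lesssim1$ and $|g_\nu|=|g|$.
\item[(E3)] Let $U$ be a finite-dimensional space of polynomials, no nonzero member of which vanishes with its gradient at all of $x_1,\dots,x_m$. If each $g_j$ is supported close enough to a point $(\tau_j,x_j)$, then
\[
\sup_{P_0}\int_U\prod_jE^*g_j(P_0+P)^2\,dP\lesssim1 .
\]
\end{enumerate}
For (E3), note that $\prod_jEg_j(P_0+\cdot)$ is the Fourier transform of the push-forward of a bounded function under the submersion $(\tau_j,x_j)_j\mapsto\sum\tau_j\delta_{x_j}\in U^*$. Now use Plancherel and (E2).

\smallskip
\textbf{Transversality.} Sets in $\R^d$ are \emph{transverse} if any $d+1$ points taken from distinct sets span a simplex of volume at least $\kappa$. Amplitudes $g_1,\dots,g_J$ are transverse if their $x$-supports are. For such a tuple we write
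\[
F(P)=\min_{j\le J}E^*g_j(P)\lesssim1 .
\]
Cutting each $g_j$ into $O(1)$ pieces bounds $F$ by a sum of $O(1)$ functions of the same kind. So we may always assume that the supports lie in balls that are very small in terms of $\kappa$. By compactness, it is then enough to prove an estimate for $F$ near each fixed configuration of points in general position.

\smallskip
\textbf{Log canonical thresholds.} Let $\mathfrak b$ be an ideal on a smooth complex variety. On a log resolution, let $E_i$ be the components of the exceptional locus and of the zero divisor of $\mathfrak b$. Let $A_i$ be the log discrepancy of $E_i$, and $b_i$ the order of $\mathfrak b$ along it. Then $\lct_x\mathfrak b=\min A_i/b_i$, the minimum being over the $E_i$ whose images contain $x$. We use the following standard facts.
\begin{enumerate}
\item[(L1)] The threshold is lower semicontinuous in algebraic families \cite[\S9.5.D]{La}.
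\item[(L2)] Suppose the components of a real polynomial map $\Phi$ generate an ideal with threshold at least $N$ at a real point. Then near that point $|\{|\Phi|\le1/R\}|\lessapprox R^{-N}$. This follows by integrating on a resolution defined over $\R$.
\item[(L3)] The arcs that have contact order one with $E_i$ map onto a dense subset of an irreducible cylinder of codimension $A_i$ in the arc space. On this cylinder $\mathfrak b$ vanishes to order at least $b_i$ \cite{ELM}.
\end{enumerate}

\section{Estimates for transverse amplitudes}\label{sec:tr}

The first lemma is a pointwise form of the Bourgain--Guth argument \cite{BG}, in which we narrow down to hyperplanes in all directions.

\begin{lemma}\label{lem:bg}
Let $g$ be an amplitude, let $J\ge d+1$, and let $A,\varepsilon>0$. For each $R\ge2$ there is a finite family of pairs $(\psi,F_\psi)$ such that, for all $P$,
\[
E^*g(P)\lesssim R^\varepsilon\Big(R^{-A}+\max|\psi|\,F_\psi(P\circ\psi)\Big).
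\]
Here $\psi$ is a box with $\delta_d\gtrsim R^{-A}$, and
\[
F_\psi=\min_{j\le J}E^*\big(1_{U_j}(x)\,g(\tau,\psi x)\big)
\]
for transverse balls $U_1,\dots,U_J$. The number of pairs with given $\delta_1,\dots,\delta_d$ is $O(\prod_i\delta_i^{d-2i})$, and in particular $O(|\psi|^{-d})$. All constants, including that of transversality, are independent of $R$.
\end{lemma}

We always take $A$ so large that the term $R^{-A}$ is negligible. For $k\ge3$ put
\[
G_k(d)=\max\{2,2d-3\}+\frac{(k-3)(d-1)}3,\qquad b_k(d)=T_k(d)-G_k(d).
\]

\begin{proposition}\label{prop:broad}
For $k\ge3$ and $d\ge1$ there is $J$ such that every transverse $J$-tuple satisfies
\[
\int_{P\in\P_k,\ \|P\|\le R}F(P)^{b_k(d)}\,dP\lessapprox1 .
\]
\end{proposition}

Combine this with Lemma~\ref{lem:bg}. For $q\ge b_k(d)$, a box contributes $\lessapprox|\psi|^{q-T_k}$ to the integral of $(E^*g)^q$. There are $O(|\psi|^{-d})$ boxes of each of $O(\log^dR)$ shapes. Therefore
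\begin{equation}\label{eq:lin}
\int_{P\in\P_k,\ \|P\|\le R}E^*g(P)^{T_k+d}\,dP\lessapprox1\qquad(k\ge3).
\end{equation}

The proposition is proved by induction, starting from cubics.

\begin{lemma}\label{lem:cubic}
Let $d\ge2$ and $m=\lfloor b_3(d)/2\rfloor$. There is $J$ such that any $J$ vectors of $\R^{d+1}$ in linear general position include $y_1,\dots,y_m$ with the following property. The ideal generated by
\[
\sum_{j=1}^m\big(P(v_j)-P(v_j')\big),\qquad P\text{ a cubic form on }\C^{d+1},
\]
has log canonical threshold at least $N_3+1$ at the point $v=v'=y$.
\end{lemma}

The inductive step restricts to a hyperplane, as in the Horace method of polynomial interpolation. A hyperplane meets only $d$ of the supports, so we also need an estimate for the vertices of a simplex.

\begin{lemma}\label{lem:simplex}
Let $k\ge4$, and suppose that Proposition~\ref{prop:broad} holds for $(k,d)$. Put $s=T_k-d/3$. Then transverse amplitudes $g_0,\dots,g_d$ satisfy
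\[
\int_{P\in\P_k,\ \|P\|\le R}\prod_{j=0}^d|Eg_j(P)|^{s/(d+1)}\,dP\lessapprox1 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:broad}]
If $d=1$, apply (E3) with $U=\P_k$ and $m=\lceil(k+1)/2\rceil$ distinct points, and note that $2m\le b_k(1)$.

Let $k=3$ and $d\ge2$. With $y=\tau^{1/3}(1,x)$, the phase $\tau P(x)$ is a cubic form in $y$. Choose $m$ of the supports by Lemma~\ref{lem:cubic}, and let $\Phi$ be the vector of its $N_3+1$ generators. Majorize the ball $\|P\|\le R$ by a Fej\'er kernel and expand the squares. By (L2),
\[
\int_{\|P\|\le R}\prod_{j=1}^m|Eg_j|^2\,dP\lesssim R^{N_3+1}\,|\{|\Phi|\lesssim1/R\}|\lessapprox1 .
\]
By (E2) the same holds for $E^*$. Since $2m\le b_3(d)$, this settles the case $k=3$.

Now let $k\ge4$ and $d\ge2$, and assume the proposition for $(k-1,d)$ and $(k,d-1)$. Put $s=T_k(d-1)-(d-1)/3$, so that $b_k(d)=b_{k-1}(d)+s$ and $s\ge d$. Take $d$ more amplitudes than are needed for $(k-1,d)$. Then
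\[
F^{b_k(d)}\le\Big(\min_{j>d}E^*g_j\Big)^{b_{k-1}(d)}\prod_{j\le d}(E^*g_j)^{s/d}.
\]
By (E2) we may replace $E^*$ by $|E|$ in the last product.

The Blaschke--Petkantschin formula \cite[Theorem~7.2.7]{SW} reads
\[
dx_1\cdots dx_d=C\,\Delta\ d_\Pi x_1\cdots d_\Pi x_d\,d\Pi .
\]
Here $\Pi$ is the hyperplane through $x_1,\dots,x_d$, and $\Delta$ is the $(d-1)$-dimensional volume of their simplex. On our small supports $\Delta$ is a determinant of constant sign. So it is a sum of $d!$ products of bounded functions of the separate points. By H\"older's inequality, $\prod_{j\le d}|Eg_j(P)|^{s/d}$ is bounded by an integral over $\Pi$ of $O(1)$ terms
\[
\prod_{j\le d}|Eg_{j,\Pi}(P|_\Pi)|^{s/d},
\]
where the $g_{j,\Pi}$ are transverse amplitudes on $\Pi$. Only hyperplanes meeting the first $d$ supports occur.

Fix such a $\Pi=\{\ell=0\}$, with $|\nabla\ell|=1$. Write $P=P_0+\ell Q$, where $P_0$ is constant in the normal direction and $Q\in\P_{k-1}$. On the supports with $j>d$ we have $|\ell|\approx1$. Absorb $P_0$ by (E1) and substitute $\tau'=\tau\ell(x)$. The case $(k-1,d)$ then bounds the integral of the first factor over $Q$, uniformly in $P_0$. The second factor does not depend on $Q$. Its integral over $P_0$ is bounded by Lemma~\ref{lem:simplex} in dimension $d-1$.
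\end{proof}

For $k=2$ we use the following substitute.

\begin{lemma}\label{lem:jets}
There is $J$ such that any $J$ points of $\R^d$ in general position include $d+1$ points with the following property. For suitable $\ell_i\in x_i+\spn(1,x_1,\dots,x_{i-1})$, no nonzero member of
\[
\P_2+\spn\{\ell_i^2\ell_l:\ i,l\ge1,\ i+l\le d\}
\]
vanishes with its gradient at all $d+1$ points.
\end{lemma}

\section{Proofs of Theorems}\label{sec:thm}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
Choose the last pair $(k,h)$ with $n_{k,h}<n$. Then $c_{k,h}(p_*)=n$. Also $n\ge k+1$, because $n_{k,h}\ge k$. If $k=2$, then $n>n_{2,h}=(h+1)d-h(h-1)/6$, so \eqref{eq:deo} applies and gives the result. We therefore assume $k\ge3$.

We extend a fixed function from $M$ to $\R^n$ by averaging over boxes. On each box we use only normal frequencies that make the phase essentially linear. If these frequencies fail to determine the direction of the box, we show that there are correspondingly more of them.

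\medskip\noindent\textbf{Step I: Reduction.}
Suppose $u\ne0$. Multiplying $\widehat u$ by a cutoff gives a compactly supported $T\ne0$, carried by a graph $\{(x,\Phi(x))\}$ with $\Phi\in C_c^n$. We have $\check T\in L^p\cap L^\infty$, so we may take $p=p_*$.

Since $n-1>n/2$, functions in $C_c^{n-1}(\R^n)$ have Fourier transform in $L^1\cap L^2$. Thus $T$ has order at most $n-1$, and multiplication by a $C^{n-1}$ function preserves the condition $\check T\in L^p$. Let $q=y-\Phi(x)$. Then $q^\alpha T=0$ for $|\alpha|=n$, by \cite[Theorem~2.3.3]{Ho}. Replace $T$ by a nonzero $q^\alpha T$ with $|\alpha|$ maximal, so that $q_lT=0$ for all $l$. A $C^n$ function vanishing on the graph has the form $\sum q_l\Psi_l$ with $\Psi_l\in C^{n-1}$. Hence, for $\Psi\in C^n$, the pairing $\langle T,\Psi\rangle$ depends only on $\Psi(x,\Phi(x))$.

Fix a restriction $a\in C_c^n(\R^d)$ for which this pairing is nonzero. We will find $\Psi_R\in C^n$ with $\Psi_R(x,\Phi(x))=a(x)$, $\widehat\Psi_R\in L^1$, and
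\begin{equation}\label{eq:goal}
\|\widehat\Psi_R\|_{p'}\lesssim1,\qquad\|\widehat\Psi_R\|_2\to0\quad(R\to\infty).
\end{equation}
Then $\widehat\Psi_R\to0$ weakly in $L^{p'}$, while $\int\check T\,\widehat\Psi_R$ is a nonzero constant. This is a contradiction.

\medskip\noindent\textbf{Step II: The frequencies attached to a box.}
Put $m=d-h$, $r=R^{-1/(k+1)}$ and $\delta=R^{-1/(k(k+1))}$. Let $w\in\R^d$ have its first $h$ entries equal to $1/(k+1)$ and the others equal to $1/k$. For $z\in\R^d$ and $A\in[0,1]^{m\times h}$ define
\[
\psi_{z,A}(s,t)=z+r(s,\,As+\delta t),\qquad(s,t)\in\R^h\times\R^m .
\]
Its Jacobian is $v=R^{-|w|}$, where $|w|=\sum w_i$.

For $\eta\in\R^{n-d}$ with $|\eta|\le R$, the function $\varphi=\eta\cdot\Phi\circ\psi_{z,A}$ satisfies $|\partial^\alpha\varphi|\lesssim R^{1-w\cdot\alpha}$ for $1\le|\alpha|\le n$. This bound is $O(1)$ when $|\alpha|>k$. Let
\[
D=\{|\eta|\le R:\ |\partial^\alpha\varphi(0)|\le1\text{ for }2\le|\alpha|\le k\},\qquad
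V=R^{\,n-d-\sum_{2\le|\alpha|\le k}(1-w\cdot\alpha)}.
\]
For $\eta\in D$, the function $\varphi$ minus its affine part is bounded in $C^n$ on the unit ball.

Consider the symmetric matrices $Q_i=(\partial_{s_i}\partial_{t_l}\partial_{t_{l'}}\varphi(0))_{l,l'}$ for $1\le i\le h$. We claim that there are an integer $j=j(z,A)\in[0,hm]$ and a set $D'_{z,A}\subset D$ such that
\begin{equation}\label{eq:dich}
|D'_{z,A}|\gtrsim V\delta^{-j},\quad\text{and on $D'_{z,A}$ a minor of }\operatorname{diag}(Q_1,\dots,Q_h)\text{ of order }hm-j\text{ is}\gtrsim1 .
\end{equation}
Minors are taken in absolute value, and a minor of order zero equals $1$.

We use repeatedly the following fact. If a linear functional is $O(\mu)$ on a symmetric convex body, with $\mu\ge1$, then it is at most $1$ in absolute value on a proportion $\gtrsim1/\mu$ of the body.

The linear map $L\eta=(Q_1,\dots,Q_h)$ takes values in a space $\mathcal S$ of dimension $\sigma=h\binom{m+1}2$. It satisfies $|L\eta|\lesssim\mu:=R^{1-1/(k+1)-2/k}$, and $\mu\ge1/\delta$ because $k\ge3$. Define $\widetilde D$ like $D$, but without the conditions on the entries of the $Q_i$. Then $|\widetilde D|\gtrsim V\mu^\sigma$. Let $j'$ be the number of semi-axes shorter than $1$ of the (possibly degenerate) John ellipsoid of $L(\widetilde D)$. Only the other $\sigma-j'$ directions need to be cut down, so
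\[
|D|\gtrsim V\mu^{j'}\ge V\delta^{-j'}.
\]
Moreover $L(D)$ contains a ball of radius $\approx1$ about the origin in a subspace of codimension $j'$.

If $j'\ge hm$, take $j=hm$ and $D'_{z,A}=D$. Otherwise take $j=j'$. Symmetric matrices of corank $c$ have codimension $\binom{c+1}2\ge c$. So the tuples of total corank greater than $j$ have codimension greater than $j$ in $\mathcal S$, and they contain no subspace of codimension $j$. By compactness of the Grassmannian, some minor of order $hm-j$ has supremum $\gtrsim1$ on $D$. By the Remez inequality for convex bodies \cite{BrG}, it is $\gtrsim1$ on half of $D$. This proves \eqref{eq:dich}. All choices can be made measurably in $(z,A)$.

\medskip\noindent\textbf{Step III: The extension.}
Let $\chi\ge0$ be smooth, with integral $1$ and support in a ball of small fixed radius $c_0$ about the origin. Put $\chi_{z,A}=v^{-1}\chi\circ\psi_{z,A}^{-1}$, so that $\int\chi_{z,A}(x)\,dz=1$. Define
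\[
H(x,\eta)=\iint\chi_{z,A}(x)\frac{1_{D'_{z,A}}(\eta)}{|D'_{z,A}|}\,dz\,dA,\qquad
\Psi_R(x,y)=a(x)\int e\big(\eta\cdot(y-\Phi(x))\big)H(x,\eta)\,d\eta .
\]
Since $\int H\,d\eta=1$, the restriction of $\Psi_R$ to the graph is $a$. For $\eta\in D$, the Fourier transform of $a\,\chi_{z,A}\,e(-\eta\cdot\Phi)$ has $L^1$ norm $O(v^{-1})$, by rescaling and Step II. Hence
\begin{equation}\label{eq:L1}
\|\widehat\Psi_R\|_1\lesssim v^{-1}.
\end{equation}

Next fix $x$, $\eta$ and $j$. Let $\mathcal E_j$ be the set of $A$ for which some $z$ has $\chi_{z,A}(x)\ne0$, $\eta\in D'_{z,A}$ and $j(z,A)=j$. Let $C$ be the third derivative of $\eta\cdot\Phi$ at $x$. Put $v_i=(e_i,Ae_i)$ and $f_l=(0,e_l)$, and define the quadratic map
\[
\Theta(A)=\big(r^3\delta\,C(v_i,v_i,f_l)\big)_{i\le h,\ l\le m}.
\]
Its entries are the derivatives $\partial_{s_i}^2\partial_{t_l}\varphi$ at the point $\psi_{z,A}^{-1}(x)$. So $|\Theta|\lesssim1$ on $\mathcal E_j$. Its differential is $2\delta^{-1}\operatorname{diag}(Q_1,\dots,Q_h)$, with the $Q_i$ evaluated at that same point. Moving the point of evaluation from $0$ changes the $Q_i$ by $O(c_0)$. By \eqref{eq:dich}, at each $A\in\mathcal E_j$ some minor of $d\Theta$ of order $hm-j$ is $\gtrsim\delta^{j-hm}$.

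For each minor, freeze the $j$ variables that it does not involve, and apply the area formula and B\'ezout's theorem. This gives $|\mathcal E_j|\lesssim\delta^{hm-j}$. Therefore
\[
H(x,\eta)\lesssim\sum_j\delta^{hm-j}\,\delta^jV^{-1}\lesssim\delta^{hm}V^{-1}.
\]
By Plancherel in $y$ and $\int H\,d\eta=1$, we get $\|\widehat\Psi_R\|_2^2\lesssim\delta^{hm}V^{-1}$. Interpolating with \eqref{eq:L1},
\[
\|\widehat\Psi_R\|_{p'}^p\lesssim v^{2-p}\delta^{hm}V^{-1}
=R^{\,(p-1-T_k)|w|+N_k-\frac{hm}{k(k+1)}-n}=R^{\,c_{k,h}(p)-n}=1 .
\]
The same identity shows that $\|\widehat\Psi_R\|_2^2\lesssim v^{p-2}\to0$. This proves \eqref{eq:goal}.\qed

\subsection{Proof of Theorem~\ref{thm:moment}}
Write $p=p_{k,h}$. We reduce to transverse amplitudes on boxes. We then interpolate estimates for several sets of monomials, with weights chosen so that the shape of the box cancels. The case $k=2$, $h<d$ is deduced at the end, and is excluded until then.

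\medskip\noindent\textbf{Step I: From $I$ to $E^*$.}
It suffices to prove
\begin{equation}\label{eq:cone}
\int_{P\in\P_K,\ \|P\|\le R}E^*g(P)^p\,dP\lessapprox R^{N_K-n_{k,h}}
\end{equation}
for $g=a(\tau)1_\Omega(x)$, uniformly over $a$ with $\|a\|_{C^2}\le1$ supported in $\frac12\le|\tau|\le2$. The reduction is a variant of the stationary set method of \cite{BGZZ}.

For a large integer $L$, let $\phi$ be the $L$-th derivative of the $2L$-fold convolution power of $1_{[0,1/2]}$. Put $W(c)=\int_\Omega\phi(P(x)-c)\,dx$. As a function of $(c,P)$ this is a parametric integral of a semialgebraic function. By \cite[Theorem~1.3]{CM} it is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DMM}. So $W$ has $O(1)$ intervals of monotonicity. Since $\int W(c)e(c)\,dc=\widehat\phi(1)I(P)$ and $\widehat\phi(1)\ne0$, integration by parts gives $|I(P)|\lesssim\sup|W|$.

For $\|P\|\le R$, the function $W$ is supported in $|c|\lesssim R$. Decomposing $\widehat\phi$ dyadically gives
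\[
|I(P)|\lesssim\sum_{j\in\mathbb Z}2^{-(L-3)|j|}\sup_{|c|\lesssim R}E^*g_j\big(2^j(P-c)\big),
\]
with each $g_j$ of the stated form. By (E1), the $p$-th power of the supremum is bounded by the integral over the constant term. Rescaling by $2^j$ costs $2^{C|j|}$, with $C$ independent of $L$. For large $L$ the sum converges, and the theorem follows from \eqref{eq:cone}.

\medskip\noindent\textbf{Step II: Reduction to one box.}
Apply Lemma~\ref{lem:bg} with $J$ large. Fix a pair $(\psi,F_\psi)$ and write $F=F_\psi$. Put
\[
\lambda_\alpha=\max\{1,R\delta^\alpha\},\qquad\mathcal R=\{P\in\P_K:\ |P_\alpha|\lesssim\lambda_\alpha\}.
\]
If $\|P\|\le R$, the coefficients of $P\circ\psi$ are $O(R\delta^\alpha)$. By a change of variables and (E1),
\[
\int_{\|P\|\le R}F(P\circ\psi)^p\,dP\lesssim R^{N_K+1}\fint_{\mathcal R}F^p .
\]
We will find weights $\theta_\alpha\ge0$ with
\begin{equation}\label{eq:weights}
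\fint_{\mathcal R}F^p\lessapprox\prod_\alpha\lambda_\alpha^{-\theta_\alpha},\qquad
\sum_\alpha\theta_\alpha\alpha_i=p+d-2i,\qquad\sum_\alpha\theta_\alpha=n_{k,h}+1 .
\end{equation}
The boxes of one shape then contribute
\[
\lessapprox R^{N_K+1}\prod_i\delta_i^{p+d-2i}\prod_\alpha(R\delta^\alpha)^{-\theta_\alpha}=R^{N_K-n_{k,h}},
\]
and \eqref{eq:cone} follows.

Call $(\A,q)$ \emph{admissible} if $\fint_{\mathcal R}F^q\lessapprox\prod_{\alpha\in\A}\lambda_\alpha^{-1}$. By Fubini, this holds if the integral of $F^q$ over the points of norm $O(R)$ in any translate of $\spn\{x^\alpha:\alpha\in\A\}$ is $\lessapprox1$.

\medskip\noindent\textbf{Step III: The case $k\ge3$.}
Let $b=b_k(d)$ and $\A_0=\{|\alpha|\le k\}$. By Proposition~\ref{prop:broad} and (E1), the pair $(\A_0,b)$ is admissible. For $h\ge2$, so that $K=k+1$, we need two further kinds of admissible pairs.

First, we have
\begin{equation}\label{eq:vdc}
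F(P)\lesssim(1+\|P\|)^{-1/k}\qquad(P\in\P_{k+1}).
\end{equation}
Indeed, two integrations by parts in $\tau$ give $F(P)\lesssim\min_j\int_{U_j}(1+|P(x)|)^{-2}dx$. A nonzero polynomial of degree at most $k+1$ cannot have multiplicity $k+1$ at $d+1$ affinely independent points, for its homogenization would be independent of all variables. By compactness, after subdividing the balls, some derivative of $P$ of order at most $k$ is $\gtrsim\|P\|$ throughout one of them. On that ball $|\{|P|\le\lambda\}|\lesssim(\lambda/\|P\|)^{1/k}$ by \cite{CCW}, and \eqref{eq:vdc} follows.

Let $\A'$ consist of $\A_0$ and the exponents $ke_i+e_l$ with $i+l\le\min\{h,3\}$. By \eqref{eq:vdc}, each additional coefficient can be integrated against $F^k$ with a logarithmic loss. So $(\A',\,b+k|\A'\setminus\A_0|)$ is admissible.

Second, for $3\le j<h$, let $\A_j$ consist of $\A_0$ and the exponents of all monomials of degree $k+1$ in $x'=(x_1,\dots,x_j)$. Put $q=T_{k+1}(j)+j$. We claim that $(\A_j,b+q)$ is admissible. Let $g_1$ be one of the amplitudes defining $F$. By Jensen's inequality,
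\[
F(P)^{b+q}\lesssim F(P)^b\int E^*\big(g_1(\cdot,\cdot,x'')\big)\big(P(\cdot,x'')\big)^q\,dx'',
\]
where the last $E^*$ acts in dimension $j$. Fix $x''$. The map $P\mapsto P(\cdot,x'')$ sends the span of the monomials of $\A_j$ onto $\P_{k+1}(\R^j)$, and its kernel lies in $\P_k$. Integrate $F^b$ over the kernel, using Proposition~\ref{prop:broad} and (E1). Then integrate the other factor over the image, using \eqref{eq:lin}. This proves the claim.

Now apply H\"older's inequality with weight $2/(k+1)$ on $\A'$, weight $2/\binom{j+k}k$ on $\A_j$, and the remaining weight on $\A_0$. The remaining weight is positive, since
\[
\frac12+\sum_{j\ge3}2\Big/\binom{j+3}3=\frac45 .
\]
The resulting power of $F$ is $b+\sum_{j<h}\gamma_j$, where
\[
\gamma_j=\frac{2jk}{k+1}\quad(j\le2),\qquad\gamma_j=2+\frac{2k}{j+1}+\frac{2j}{\binom{j+k}k}\quad(j\ge3).
\]
For $k=3$ the first six values are $\frac32,3,\frac{19}5,\frac{24}7,\frac{89}{28},3$, and the later ones are less than $3$. Thus $\sum_{j<h}\gamma_j\le3(h-1)$. Raising $k$ by one increases $\gamma_1,\dots,\gamma_4$ by at most $\frac1{10},\frac15,\frac12,\frac25$, and each later $\gamma_j$ by at most $\frac13$. So it increases the sum by at most $(h-1)/3$. Hence, for all $k\ge3$ and $1\le h\le d$,
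\[
b+\sum_{j<h}\gamma_j\le T_k-G_k(d)+(h-1)\Big(3+\frac{k-3}3\Big)\le T_k-2d+3h\le p .
\]

Since $F\lesssim1$, we obtain the first condition in \eqref{eq:weights}, with $\theta_\alpha=1$ for $|\alpha|\le k$. The exponents of all monomials of degree $k+1$ in $j$ variables sum to $\binom{j+k}k(e_1+\dots+e_j)$. So the weights in degree $k+1$ satisfy
\[
\sum_{|\alpha|=k+1}\theta_\alpha\alpha=2\sum_{j<h}(e_1+\dots+e_j)=2\sum_i(h-i)_+e_i ,
\]
and their total is $h(h-1)/(k+1)$.

Since $\lambda_\alpha\ge1$, we may lower any weight. We lower by $2/k$ the weights of the exponents $(k-1)e_i+e_l$ with $i+l\ge d+h+1$. These exponents are distinct, and there are $(d-h)(d-h+1)/2$ of them. This subtracts $2\sum_i(i-h)_+e_i$ from $\sum\theta_\alpha\alpha$. Now $\sum\theta_\alpha\alpha_i=T_k+2(h-i)=p+d-2i$ and $\sum\theta_\alpha=n_{k,h}+1$, which is \eqref{eq:weights}.

\medskip\noindent\textbf{Step IV: The case $k=2$.}
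Here $p=2h+2$. Suppose first that $h=d$. Let $\A$ consist of the exponents with $|\alpha|\le2$ and the exponents $2e_i+e_l$ with $i+l\le d$. Take $\ell_1,\dots,\ell_d$ from Lemma~\ref{lem:jets}. Since $1\gtrsim\delta_1\ge\dots\ge\delta_d$, the parallelepiped $\{\sum_{\alpha\in\A}c_\alpha\ell^\alpha:|c_\alpha|\le\lambda_\alpha\}$ lies in a bounded multiple of $\mathcal R$. Averaging over its translates and using (E3) shows that $(\A,2d+2)$ is admissible. Take $\theta_\alpha=1$ for $|\alpha|\le2$, and $\theta_\alpha=\frac23$ on the rest of $\A$. Then
\[
\sum\theta_\alpha\alpha_i=T_2+2(d-i)=p+d-2i,\qquad\sum\theta_\alpha=N_2+1+\frac{d(d-1)}3 ,
\]
which is \eqref{eq:weights}.

Finally let $h<d$. Let $V_d(R)$ be the measure of the set of $x_0,\dots,x_h,y_0,\dots,y_h\in\Omega$ with
\begin{equation}\label{eq:sys}
\Big|\sum_aP(x_a)-\sum_aP(y_a)\Big|\lesssim\|P\|/R\qquad\text{for all }P\in\P_3 .
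\end{equation}
By comparison with Fej\'er kernels, the normalized moment in the theorem is comparable to $V_d(R)$, up to changing $R$ by a constant factor. The case just proved, in dimension $h$, gives $V_h(R)\lessapprox R^{-h(h+1)+h(h-1)/6}$ for any cube.

Let $\Pi$ be the $h$-plane through the $x_a$. Write $x_a'$ for $x_a$ in coordinates on $\Pi$, and $y_a=(y_a',y_a'')$ with $y_a''$ normal to $\Pi$. Let $X$ and $Y$ be the square matrices with rows $(1,x_a')$ and $(1,y_a')$. The Blaschke--Petkantschin formula gives $dx=C|\det X|^{d-h}dx'\,d\Pi$. The points $x',y'$ satisfy \eqref{eq:sys} in $\Pi$, and in particular $X^TX=Y^TY+O(1/R)$.

By \eqref{eq:sys}, each normal coordinate $\nu=(y''_{a,l})_a\in\R^{h+1}$ satisfies $|\nu|^2\lesssim1/R$ and $|Y^T\nu|\lesssim1/R$. Such $\nu$ form a set of measure
\[
\lesssim R^{-h-1}\det(Y^TY+R^{-1}\mathrm{Id})^{-1/2}\lesssim R^{-h-1}|\det X|^{-1}.
\]
There are $d-h$ normal coordinates, so the determinants cancel. Therefore $V_d(R)\lesssim R^{-(h+1)(d-h)}V_h(R)\lessapprox R^{-n_{2,h}}$.\qed

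\subsection{Proof of Theorem~\ref{thm:main}(ii)}
Choose the last pair $(k,h)$ with $n_{k,h}\le n$, and put $K=k+1$. Theorem~\ref{thm:moment} applies with this $K$ both at $p_{k,h}$ and at the next node. By H\"older's inequality, it holds with $R^{-c(p)+\varepsilon}$ on the right for every $p$ between these nodes.

Choose $X=(X_1,\dots,X_n)$ uniformly from a ball in the space of polynomial maps of degree at most $K$ with $X(0)=0$. Put $u(\xi)=I(\xi\cdot X)$, with $\Omega=[0,1]^d$. For $|\xi|\approx R$, the polynomial $\xi\cdot X$ has norm $O(R)$, and its law has density $O(R^{-N_K})$. Hence
\[
\mathbb E\int_{|\xi|\approx R}|u(\xi)|^p\,d\xi\lessapprox R^{\,n-c(p)}.
\]
For $p$ slightly larger than $p_*$ we have $c(p)>n$, so this is summable over dyadic $R$. Take a sequence of such $p$ decreasing to $p_*$. Since $u$ is bounded, almost surely $u\in L^p$ for every $p>p_*$.

Since $n>2d$, almost every $X$ is an injective immersion. Indeed, each of the conditions $X(x)=X(x')$ with $x\ne x'$, and $\partial_vX(x)=0$ with $|v|=1$, has codimension $n$ and depends on at most $2d$ parameters. So $X$ embeds a neighborhood of $\Omega$. The transform $\widehat u$ is supported in $X(\Omega)$, and $u(0)=1$.\qed

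\subsection{Proof of Theorem~\ref{thm:tarry}}
Repeat Step I of the proof of Theorem~\ref{thm:moment}, with \eqref{eq:lin} in place of \eqref{eq:cone}. This shows that the integral of $|I(P)|^{T_k+d}$ over $\|P\|\le R$ is $\lessapprox1$. The van der Corput estimate $|I(P)|\lesssim\|P\|^{-1/k}$, valid for $P\in\P_k$ with $P(0)=0$ \cite{ACK,CCW}, gives a power saving on dyadic shells for every larger exponent. Divergence for $p<T_k+d$ is proved in \cite{ACK} for $d=1$, and in \cite{BS} for $d\ge2$.\qed

\section{Proofs of Lemmas}\label{sec:lem}

\subsection{Proof of Lemma~\ref{lem:bg}}
Fix $P$ and a function $\chi$ from the definition of $E^*$. Put $f(x)=\int e(\tau P(x))g\chi\,d\tau$. Let $\Lambda$ be a large constant, and let $\rho=c\Lambda^{-d}$ with $c$ small. Take a smooth partition of unity $(\omega_\nu)$ on the closed unit ball, consisting of $O(\rho^{-d})$ functions supported in balls of radius $\rho$.

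We construct cutoffs $0\le\chi_i\le1$, starting from a fixed $\chi_0$ that equals $1$ on the support of $f$. Let $\psi_i$ map the unit ball affinely onto the smallest ellipsoid containing $\supp\chi_i$. Stop if $|\det\psi_i|<R^{-A}$; in that case $|\int f\chi_i|\lesssim R^{-A}$. Otherwise call $\nu$ \emph{significant} if
\[
\Big|\int f\chi_i\,(\omega_\nu\circ\psi_i^{-1})\Big|\ge c\rho^d\Big|\int f\chi_i\Big| .
\]
The other $\nu$ contribute at most half of $|\int f\chi_i|$.

Select centers of significant balls one at a time, each at distance at least $1/\Lambda$ from the affine span of any $d$ or fewer earlier ones. If we obtain $J$ centers, stop. Any $d+1$ of them then span a simplex of volume $\gtrsim\Lambda^{-d}$.

Otherwise all significant centers lie within $1/\Lambda$ of one of at most $2^J$ proper affine subspaces. Divide them into groups accordingly. For the best group, the function $\chi_{i+1}=\chi_i\sum_{\nu\in\text{group}}\omega_\nu\circ\psi_i^{-1}$ satisfies
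\[
\Big|\int f\chi_i\Big|\le2^{J+1}\Big|\int f\chi_{i+1}\Big|,\qquad|\det\psi_{i+1}|\le C_d\Lambda^{-1}|\det\psi_i| .
\]
The process stops after $O(1+A\log R/\log\Lambda)$ steps. For large $\Lambda$, the accumulated factor is $O(R^{\varepsilon/2})$.

The supports are nested, so by John's theorem the maps $\psi_{i'}^{-1}\psi_i$ with $i'\le i$ are bounded in terms of $d$ alone. Thus $\chi_i\circ\psi_i$ is a product of $i+1$ functions that are bounded by $1$ and have $C^{d+2}$ norm $O_\Lambda(1)$. Its own norm is therefore $O_\Lambda((i+1)^{d+2})=O(R^{\varepsilon/2})$.

It remains to replace the last $\psi_i$ by a box $\psi$ from a fixed family, in such a way that $\psi^{-1}\psi_i$ and its inverse are bounded in terms of $d$. For given dyadic semi-axes $\delta$, we may move the center within a set of measure $\approx|\psi|$. We may also move the frame within a subset of the orthogonal group of measure $\approx\prod_{i<j}\delta_j/\delta_i$. A maximal separated family therefore has
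\[
O\Big(|\psi|^{-1}\prod_{i<j}\delta_i/\delta_j\Big)=O\Big(\prod_i\delta_i^{d-2i}\Big)
\]
members. In the coordinates of $\psi$, the $J$ selected balls lie in transverse balls $U_j$ of radius $O(\rho)$ centered on a fixed grid. There are $O_\Lambda(1)$ choices for these balls. The definition of significance now gives the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:simplex}}
Put $\theta=\frac{4d}{3(2d+3)}<1$ and $q=s-2d\theta$. We have
\begin{equation}\label{eq:num}
q\ge b_k(d),\qquad q+\theta(kd+k-1)\ge T_k+d .
\end{equation}
The second inequality follows from $k\ge4$. The first says that $G_k(d)\ge\frac{d(10d+3)}{3(2d+3)}$. For $d=1,2$ it follows from $2\ge\frac{13}{15}$ and $\frac73\ge\frac{46}{21}$. For $d\ge3$ it follows from $G_4(d)=\frac{7d-10}3$ and $4d^2-2d-30\ge0$.

By symmetry we may integrate only over the set where $|Eg_0|$ is the largest factor. Since $s/(d+1)\ge2\theta$, the integrand there is at most $|Eg_0|^qW^\theta$, where $W=\prod_{j=1}^d|Eg_j|^2$. Apply Lemma~\ref{lem:bg} to $g_0$, and fix a pair with $F_\psi\not\equiv0$. We show that the remaining $d$ amplitudes gain a power of $|\psi|$.

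Choose $z'$ in the $x$-support of $g_0$ with $|\psi^{-1}z'|\lesssim1$. Choose $x_j$ in the $x$-support of $g_j$ for $1\le j\le d$. The affine functions $m_i(x)=\langle Oe_i,x-z'\rangle$ satisfy $\|m_i\circ\psi\|\lesssim\delta_i$. By transversality, the matrix $(m_i(x_j))$ has bounded inverse. Apply Gaussian elimination with pivoting, starting from $i=d$. After relabelling the points, we get $\ell_i\in m_i+\spn(m_{i+1},\dots,m_d)$ with bounded coefficients and
\[
\|\ell_i\circ\psi\|\lesssim\delta_i,\qquad|\ell_i(x_i)|\approx1,\qquad\ell_i(x_j)=0\quad(j>i).
\]

Put $\ell_0=1$ and $\delta_0=1$. Let $U$ be spanned by the polynomials $\ell_i^{k-1}\ell_l$ with $1\le i\le d$ and $0\le l\le d$. For affine $\ell$, the polynomial $\ell_i^{k-1}\ell$ vanishes with its gradient at $x_j$ for $j>i$. Its value and gradient at $x_i$ determine $\ell$. So the values and gradients at $x_1,\dots,x_d$ define a block triangular isomorphism on $U$, with bounded inverse. Thus (E3) applies to $W$, uniformly in $\psi$.

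The parallelepiped
\[
\mathcal D=\Big\{\sum c_{il}\,\ell_i^{k-1}\ell_l:\ |c_{il}|\le\delta_i^{1-k}\delta_l^{-1}\Big\}\subset U
\]
has volume $\approx|\psi|^{-(kd+k-1)}$. By (E3) and Jensen's inequality,
\[
\sup_P\fint_{\mathcal D}W(P+P')^\theta\,dP'\lesssim|\psi|^{\theta(kd+k-1)}.
\]
For $P'\in\mathcal D$ we have $\|P'\circ\psi\|\lesssim1$, so translation by $P'$ changes $F_\psi(P\circ\psi)$ by a bounded factor. Average over $\mathcal D$, and use Proposition~\ref{prop:broad} and \eqref{eq:num}:
\[
|\psi|^q\int_{\|P\|\le R}F_\psi(P\circ\psi)^q\,W(P)^\theta\,dP\lessapprox|\psi|^{\,q-T_k+\theta(kd+k-1)}\lesssim|\psi|^d .
\]
Summing over the boxes proves the lemma.\qed

\subsection{Generic points}
The last two proofs use the following selection principle.

\begin{lemma}\label{lem:select}
Let $\mathcal N\subset(\C^{d+1})^m$ be Zariski closed and defined over $\mathbb Q$. Suppose that $\mathcal N$ contains no set $Z^m$ with $Z$ an irreducible variety spanning $\C^{d+1}$. Then there is $J$ such that any $J$ vectors in linear general position include $m$ distinct ones that form a tuple outside $\mathcal N$.
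\end{lemma}

\begin{proof}
Suppose not. The field $\C$ is $\aleph_1$-saturated, so there is an infinite sequence in linear general position all of whose $m$-tuples of distinct terms lie in $\mathcal N$. Let $Z$ be a positive-dimensional component of its Zariski closure. The terms lying in $Z$ are dense in $Z$. Hence $Z$ spans, and $Z^m\subset\mathcal N$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:jets}}
We homogenize. For linear forms $\ell_i\in y_i+\spn(y_0,\dots,y_{i-1})$, $0\le i\le d$, let $U_\ell$ be spanned by the cubic monomials in the $\ell_i$ that are divisible by $\ell_0$, together with the $\ell_i^2\ell_l$ with $i,l\ge1$ and $i+l\le d$. Let $\mathcal N$ be the set of $(d+1)$-tuples such that, for every $\ell$, some nonzero $P\in U_\ell$ has zero gradient at all the points. For a real tuple outside $\mathcal N$, the good choices of $\ell$ form a nonempty Zariski open set, which contains a real one. By Lemma~\ref{lem:select}, it suffices to exclude $Z^{d+1}\subset\mathcal N$ for $Z$ irreducible and spanning.

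Take an analytic arc $\gamma$ in $Z$ with linearly independent coordinates. Center it at a point where the Wronskians of $\gamma_0,\dots,\gamma_i$ are nonzero for all $i$. We can then choose $\ell$ so that, after scaling, $\ell_i(\gamma(t))=t^i+O(t^{i+1})$. If $Z^{d+1}\subset\mathcal N$, let $d+1$ points of the arc tend to $\gamma(0)$. In the limit we get $0\ne P=\sum P_\alpha\ell^\alpha\in U_\ell$ with $\nabla P(\gamma(t))=O(t^{d+1})$.

Let $N$ be the least weight $\sum_ii\alpha_i$ of a monomial occurring in $P$. The coefficient of $t^{N-l}$ in $\partial P/\partial\ell_l$ along the arc gives
\begin{equation}\label{eq:jet}
\sum_{\alpha\text{ of weight }N}P_\alpha\alpha_l=0\qquad\text{for }\max\{0,N-d\}\le l\le d .
\end{equation}
Let $c_i$ be the coefficient of $\ell_i^2\ell_{N-2i}$ when $i$ is an integer with $1\le i<N/2$ and $N-i\le d$. Put $c_i=0$ for all other real $i$.

For $i$ in the stated range, \eqref{eq:jet} holds at $l=i$ and at $l=N-i$. Subtracting these two equations cancels the coefficient of $\ell_0\ell_i\ell_{N-i}$, and leaves
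\[
2c_i=c_{i/2}-c_{(N-i)/2}.
\]
A given $c_j$ occurs on the right for at most one $i$, because $2j$ and $N-2j$ cannot both be less than $N/2$. Hence $2\sum|c_i|\le\sum|c_i|$, and all $c_i$ vanish. Then \eqref{eq:jet} at $l=b'$ shows that the coefficient of $\ell_0\ell_b\ell_{b'}$ vanishes whenever $b\le b'$ and $b+b'=N$. So no monomial of weight $N$ occurs in $P$, a contradiction.\qed

\subsection{Proof of Lemma~\ref{lem:cubic}}
We degenerate to a system that is linear in half of the variables. If its threshold were too small, we would find a large family of cubics that are singular at $m$ points, and the family would be symmetric in those points. As in the uniform position principle, the symmetry puts the points in general position with respect to the Hessians. This bounds the dimension of the family.

We first record that
\begin{equation}\label{eq:m}
\sum_{b=1}^{r-1}b(d-b)=\frac{r(r-1)(3d-2r+1)}6\le(m-d-1)\,r\qquad(1\le r\le d).
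\end{equation}
For $d=2,\dots,6$ we have $m=4,6,8,10,13$, and the maxima of $(r-1)(3d-2r+1)/6$ are $\frac12,\frac43,\frac52,4,6$. For $d\ge7$ we have $m-d-1\ge(d^2-3d+6)/4\ge(3d-1)^2/48$, and the last quantity bounds the maximum. In particular $m\ge d+2$.

\medskip\noindent\textbf{Step I: Degeneration.}
Put $N=N_3+1$ and index the points by $0,\dots,m-1$. Substitute $v_j=z_j+\epsilon u_j$ and $v_j'=z_j-\epsilon u_j$, divide by $2\epsilon$, and let $\epsilon\to0$. The generators become those of the ideal
\[
\mathfrak b=\Big(\sum_ju_j\cdot\nabla P(z_j):\ P\text{ a cubic form}\Big).
\]
By (L1), it is enough to find a tuple $z$ with $\lct_{(z,0)}\mathfrak b\ge N$. The tuples for which this fails form a closed set defined over $\mathbb Q$. By Lemma~\ref{lem:select}, we may suppose that it fails on all of $Z^m$, with $Z$ irreducible and spanning, and derive a contradiction.

\medskip\noindent\textbf{Step II: A symmetric family of jets.}
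The symmetric group $S_m$ preserves $\mathfrak b$ and $Z^m\times\{0\}$. We use equivariant tie-breaking to find an invariant divisor. Take an equivariant log resolution $\pi$ that is a composition of blow-ups and on which distinct $E_i$ in one orbit are disjoint. Remove from the base the images of those $E_i$ that do not contain $Z^m\times\{0\}$. Then $\min A_i/b_i<N$.

Perturb $\sum b_iE_i$ slightly to an invariant effective $\mathbb Q$-divisor $D=\sum d_iE_i$, such that $-D$ is $\pi$-ample and different orbits have different ratios $A_i/d_i$. Let $c=\min A_i/d_i$, and let $K_\pi$ be the relative canonical divisor. The connectedness theorem \cite[Theorem~5.48]{KM} applies to $cD-K_\pi$. It says that the union of the components with coefficient at least one is connected near each fiber of $\pi$. These components form a single orbit, they are disjoint, and each meets the fiber over a point of $Z^m\times\{0\}$. So there is only one of them. Call it $E_0$. It is invariant, and $A_0<Nb_0$.

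Put $L=b_0$ and $\O=\C[t]/(t^L)$. All dimensions below are over $\C$. By (L3), there is an irreducible invariant family of solutions $(z,u)$ of $\mathfrak b=0$ over $\O$, of codimension less than $NL$. Let $Y\subset(\O^{d+1})^m$ be the closure of its projection to $z$. The reductions modulo $t$ of the points of $Y$ are dense in a variety containing $Z^m$. So at a general point of $Y$, any $d+1$ of the $z_j$ form a basis of $\O^{d+1}$.

For general $z\in Y$, let $\nu$ be the dimension of the space of cubic forms $P$ over $\O$ with $\nabla P(z_j)=0$ for all $j$. By duality, the equations on $u$ have rank $NL-\nu$. Hence $\nu>\operatorname{codim}Y$. The pairs $(z,P)$ over a dense open subset of $Y$ therefore form an irreducible invariant variety $\mathcal I$ with
\begin{equation}\label{eq:big}
\dim\mathcal I>Lm(d+1).
\end{equation}

We pass to a dense open subset of $\mathcal I$ on which all the ranks considered below are constant. By symmetry, the Hessians $Q_j=\nabla^2P(z_j)$ have the same Smith form, with entries $t^{L-s_i}$, where $L\ge s_1\ge\dots\ge s_{d+1}\ge0$. Since $Q_jz_j=2\nabla P(z_j)=0$, we have $s_{d+1}=0$.

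Suppose $s_r>s_{r+1}$, and let
\[
K_{a,r}=\{v\in\O^{d+1}:\ Q_av\equiv0\bmod t^{L-s_{r+1}}\}.
\]
Its reduction $\overline K_{a,r}$ modulo $t$ has codimension $r$ in $\C^{d+1}$. Reduce a set of vectors $z_j$, $j\ne a$, modulo $t$ and $\overline K_{a,r}$. By symmetry, the rank of this set depends only on its cardinality. The rank of the whole set is $r$. Hence
\begin{equation}\label{eq:unif}
\text{any $r$ of the $z_j$ with $j\ne a$ are independent modulo $t$ and }\overline K_{a,r}.
\end{equation}

\medskip\noindent\textbf{Step III: The dimension count.}
We choose first $z_0,\dots,z_d$, then $P$, and then the remaining points. The first choice has dimension at most $L(d+1)^2$.

Use $z_0,\dots,z_d$ as the coordinate basis. The conditions $\nabla P(z_a)=0$ for $a\le d$ say that $P=\sum_{a<b<c}P_{abc}\,y_ay_by_c$. Thus $Q_a$ has zero diagonal, and its other entries are the coefficients whose index contains $a$. Order the triples $a<b<c$ by $c$, then by $b$, then by $a$. We claim that, once the earlier coefficients are fixed, $P_{abc}$ lies in at most two cosets of $t^{L-s_{b+1}}\O$.

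Let $r$ be the number of $i$ with $s_i>s_{b+1}$. Then $r\le b$ and $s_{r+1}=s_{b+1}$. If $r=0$, the claim is clear. Otherwise choose a set $S\subset\{0,\dots,b\}\setminus\{a\}$ with $|S|=r$ and $b\in S$. By \eqref{eq:unif}, the submodule $K_{a,r}$ contains a vector
\[
v=z_c+\sum_{i\in S}\lambda_iz_i,
\]
and $\lambda_b$ is a unit.

Let $P'$ be another choice with the same earlier coefficients, with corresponding $Q_a'$, $v'$ and $\lambda_b'$. On the index set $S\cup\{c\}$, the matrices $Q_a$ and $Q_a'$ differ only in the entries $(b,c)$ and $(c,b)$. Therefore
\[
(P_{abc}-P'_{abc})(\lambda_b+\lambda_b')=v'^{\,T}(Q_a-Q_a')\,v\equiv0\pmod{t^{L-s_{b+1}}}.
\]
Fix $P$. All $P'$ for which $\lambda_b+\lambda_b'$ is a unit give the same coset as $P$. Any two of the other $P'$ have $\lambda_b'\equiv-\lambda_b$ modulo $t$, so the same identity puts them in a common coset. This proves the claim.

There are $b(d-b)$ triples with middle entry $b$. So the choice of $P$ has dimension at most $\sum_{b=1}^{d-1}b(d-b)s_{b+1}$.

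Given $P$, each of the other $m-d-1$ points solves $\nabla P(z_j)=0$. The Zariski tangent space of these equations at $z_j$ is $\ker Q_j$, which has dimension $L(d+1)-\sum s_i$. Altogether,
\[
\dim\mathcal I\le Lm(d+1)+\sum_{b=1}^{d-1}b(d-b)s_{b+1}-(m-d-1)\sum_{i=1}^ds_i .
\]
The sequence $(s_i)$ is a nonnegative combination of the indicator functions of $\{1,\dots,r\}$ with $r\le d$. By \eqref{eq:m}, the right side is at most $Lm(d+1)$. This contradicts \eqref{eq:big}.\qed

\end{document}
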